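# Asymptotic confidence bands for extremely randomized trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Extra-Trees forest in multivariate nonparametric regression. Its trees are grown greedily on the full sample, so the same responses select the splits and fill the leaves. For a range of node sizes we show that the forest is uniformly equivalent to an unbiased kernel estimator with a universal kernel. Consequently it converges polynomially faster than any honest single tree, and it is asymptotically normal around the regression function. Regrowing it on perturbed responses gives uniform confidence bands with asymptotically exact coverage. The rates do not depend on the number of irrelevant variables, which may grow polynomially with the sample size. The results hold for almost every smooth regression function, on interior regions where its relevant partial derivatives do not vanish. The proof combines an ergodic theorem for the shape of the cells with a linearization of the greedy choice of splits.

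## 1 Introduction

Two questions have accompanied random forests since Breiman (2001): why is a forest more accurate than a tree, and how large is its error? Precise answers are available mainly when the splits ignore the responses. We address both questions for a greedy forest in common use, the extremely randomized trees (Extra-Trees) of Geurts et al. (2006). We construct uniform confidence bands for the regression function, and we show that they shrink at a rate which no honest single tree attains.

For purely random forests, Arlot and Genuer (2014) showed that averaging can reduce the order of the bias. Mourtada et al. (2020) proved that Mondrian forests exploit smoothness which Mondrian trees cannot, and Cattaneo et al. (2023) derived pointwise confidence intervals for these forests. Our starting point is the work of Neumeyer, Rabe and Trabs (2025), who obtained uniform confidence bands for centered purely random forests. For Lipschitz functions of $p$ variables their Ehrenfest forest gives bands of radius $n^{-1/(p+2)}$, up to logarithms. Such partitions cannot detect which variables matter.

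For splits that depend on the responses, consistency and rates were established by Scornet et al. (2015), Chi et al. (2022) and Klusowski and Tian (2024). The consistency theorem of Blum et al. (2023) covers Extra-Trees. Recently Xu et al. (2026) obtained locally adaptive rates for CART, while Bettinger et al. (2026) and Bettinger and Portier (2026) obtained the Lipschitz rate for trees and forests with regularly shaped leaves. None of these rates is faster than that of a well-tuned single tree.

A tree is called *honest* if the responses it averages are not used to choose its splits. Tan et al. (2022) showed that an honest tree cannot converge faster than $n^{-1/(d+2)}$, even for a linear function of $d$ variables. We know of no result that takes a greedy forest of piecewise constant trees beyond this barrier for $d\ge2$.

Inference for data-dependent forests has relied on subsampling. The limit theorems of Mentch and Hooker (2016) and Peng et al. (2022) are centered at the mean of the forest. Wager and Athey (2018) center at the regression function, but require honest trees, subsamples of size $o(n)$ and a positive probability of splitting every variable. Ritzwoller and Syrgkanis (2024) obtain simultaneous intervals at many points for subsampled estimators of this kind.

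Our main result needs neither honesty nor subsampling, and the algorithm is not modified. If the regression function $m$ depends on $d$ of the $p$ variables, we obtain a band $\mathcal C_n$ around the forest with

$$\lim_{n\to\infty}\mathbb P\big(m(x)\in\mathcal C_n(x)\ \ \forall x\in\mathcal X\big)=1-\beta$$

and radius $O_{\mathbb P}\big(\sqrt{\log n}\;n^{-1/(d+2)-\eta/2}\big)$ for some $\eta>0$. The assumptions on $m$ are stronger than those needed for purely random forests, and $\eta$ is not explicit. Section 4 discusses these restrictions.

The proof rests on two observations. First, the shape of the cell around a point $x$ approximately follows a Markov chain that forgets its starting box. Its limit law is symmetric about $x$, so the first-order bias of the trees cancels in the forest. Second, this cancellation allows cells so large that the signal dominates the noise at every split. The effect of the noise on the choice of splits is then of the same order as the usual stochastic error, but it can be linearized. That averaging smooths hard decisions is an idea of Bühlmann and Yu (2002), and we use concentration over boxes in the manner of Wager and Walther (2015).

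Section 2 introduces the model and the algorithm. Section 3 contains the kernel expansion, the rate and the central limit theorem, and Section 4 the confidence bands. All proofs are in the supplementary material.

*Notation.* For a box $A\subset\mathbb R^d$ we write $\ell_1,\dots,\ell_d$ for its side lengths, $L=L(A)$ for the largest of them and $|A|$ for its volume. Cutting coordinate $j$ at the fraction $u\in(0,1)$ divides $A$ into a lower part $A^-$ with side $u\ell_j$ and an upper part $A^+$. The constants $c,C>0$ may change from line to line and do not depend on $n$, $p$ or $x$. We write $a\lesssim b$ if $a\le Cb$. We write $a\preceq b$, or $a=\tilde O(b)$, if $|a|\le C(\log n)^Cb$.

## 2 Regression model and extremely randomized trees

We observe $n$ independent copies $(X_i,Y_i)$ of $(X,Y)$, where

$$Y=m(X)+\varepsilon,\qquad X\in[0,1]^p,\qquad p\le n^{C}.$$

The function $m$ depends on a fixed number $d\ge2$ of *active* coordinates. The algorithm does not know them, and we number them $1,\dots,d$. We regard $m$ as a function on $[0,1]^d$. For a box in $[0,1]^p$, the quantities $\ell_j$, $L$ and $|A|$ refer to the active coordinates.

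**(A1)** The error $\varepsilon$ is independent of $X$, centered and sub-Gaussian, with variance $\sigma^2>0$.

**(A2)** The active coordinates have a joint Lipschitz density $f$ on $[0,1]^d$ that is bounded away from zero. The other coordinates, if any, are i.i.d. uniform and independent of the active ones.

**(A3)** The gradient of $m$ is Lipschitz, and none of $\partial_1m,\dots,\partial_dm$ vanishes on the compact set $\mathcal X_0\subset(0,1)^d$. The region of interest is a non-empty set $\mathcal X\subset\mathcal X_0\times[b,1-b]^{p-d}$, where $b\in(0,1/2)$ is fixed.

For a box $A$, let $n(A)$ be the number of observations in it, $P(A)=\mathbb P(X\in A)$ and $m_A=\mathbb E[m(X)\mid X\in A]$. Let $\bar Y_A$, $\bar m_A$ and $\bar\varepsilon_A$ be the averages of $Y_i$, $m(X_i)$ and $\varepsilon_i$ over the observations in $A$.

An *extremely randomized tree* with node size $N$ starts from $[0,1]^p$ and treats each cell $A$ as follows.

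1. If $n(A)<N$, the cell is a leaf with prediction $\bar Y_A$.
2. Otherwise one cut point is drawn for each of the $p$ coordinates. It is uniform between the smallest and the largest value of that coordinate among the observations in $A$, and the draws are independent.
3. The cell is split by the cut with the largest score

$$\hat S_j(A,u)=4\,\frac{\sqrt{n(A^-)n(A^+)}}{n(A)}\,\big|\bar Y_{A^+}-\bar Y_{A^-}\big|.$$

Ties may be broken by any rule. Since $\hat S_j^2/16$ is the decrease in empirical variance, this is the algorithm of Geurts et al. (2006) with their default for regression, in which all variables compete at every node. The *forest* $\hat m(x)$ is the conditional expectation of the prediction of the tree given the data. Finitely many trees are treated in Corollary 4.2.

A greedy method needs the signal to be visible to a single cut. Define the population score

$$S_j(A,u)=4\,\frac{\sqrt{P(A^-)P(A^+)}}{P(A)}\,\big|m_{A^+}-m_{A^-}\big|.$$

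**(A4)** There are $C,\kappa>0$ such that, for every box $A\subset[0,1]^d$ that meets $\mathcal X_0$ and independent uniform $U_1,\dots,U_d$,

$$\mathbb P\Big(\max_{j\le d}S_j(A,U_j)\le tL(A)\Big)\le Ct^\kappa\qquad\text{for all }t>0.$$

This is related to the impurity decrease conditions of Chi et al. (2022) and Blum et al. (2023). It holds generically.

**Proposition 2.1.** *Assume (A2).*

*(a) If $f$ is a product density, $m\in C^1$ and no partial derivative of $m$ vanishes on $[0,1]^d$, then (A4) holds with $\kappa=2$.*

*(b) Let $m_0,f\in C^{2d+1}([0,1]^d)$ and $m(z)=m_0(z)+\sum_{j=1}^d\sum_{r=1}^{2d}\theta_{jr}z_j^r$. For Lebesgue almost every $\theta$, the partial derivatives of $m$ vanish only on a null set, and (A4) holds with $\kappa=1/(2d+1)$ for every compact $\mathcal X_0$ that avoids this set.*

In case (b) the set $\mathcal X_0$ can thus fill all but an arbitrarily small part of $[0,1]^d$.

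## 3 A forest that converges faster than a single tree

We first describe the limit object. Call a box in $\mathbb R^d$ *pointed* if the origin lies in its interior. Let $a(A)$ be the distance from the origin to its boundary, and let $\mathfrak c(A)$ be the sum of the coordinates of its center.

The *reference chain* $(A_i)$ on pointed boxes moves as follows. Draw independent uniform $U_1,\dots,U_d$ and select the coordinate $j$ with the largest score $s_j(U_j)$, where

$$s_j(u)=2\ell_j\sqrt{u(1-u)}.$$

Cut this coordinate at $u=U_j$ and keep the part $A_{j,u}$ that contains the origin. This is the path of a noiseless tree for the function $y_1+\dots+y_d$ under a uniform design.

The distribution function of $s_j(U_j)$ and the density of the selected pair $(j,u)$ are

$$F_j(t)=1-\sqrt{(1-t^2/\ell_j^2)_+}\quad(t\ge0),\qquad \pi_A(j,u)=\prod_{k\ne j}F_k(s_j(u)).$$

The chain commutes with dilations and with $A\mapsto-A$. Let $A^{(t)}$ be its first state of volume less than $t$, and put $g(A)=\mathbb E_A[\mathfrak c(A^{(1)})]$. Note that $|g(A)|\le dL(A)$.

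**Lemma 3.1 (Stationary leaf).** *There are $C,\delta>0$ and a probability measure $\mu$, depending only on $d$, such that $\mu$ is invariant under $A\mapsto-A$ and, for every pointed box $A$,*

$$\big\|\mathbb P_A(A^{(1)}\in\cdot)-\mu\big\|_{TV}\le C\,a(A)^{-\delta}.$$

It follows that the expected number of visits

$$G(\cdot)=\lim_{a(A)\to\infty}\mathbb E_A\sum_i\mathbb I\{A_i\in\cdot\}$$

exists on sets of boxes with volume bounded above and below. It defines a dilation invariant measure $G$, see Section A.2.

For a given box $A$ put

$$\chi_{j,u}=4\sqrt{u(1-u)}\Big(\frac{\mathbb I_{A^+}}{|A^+|}-\frac{\mathbb I_{A^-}}{|A^-|}\Big),$$

and let $\bar\chi_{k,t}$ be the average of $\chi_{k,u}$ over the two solutions of $s_k(u)=t<\ell_k$. With $t=s_j(u)$, and $F_k'(t)=0$ for $t\ge\ell_k$, define

$$\psi_A=\sum_{j}\sum_{k\ne j}\int_0^1 g(A_{j,u})\,F_k'(t)\prod_{l\ne j,k}F_l(t)\;\big(\chi_{j,u}-\bar\chi_{k,t}\big)\,du, \tag{3.1}$$

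$$K=\int\frac{\mathbb I_A}{|A|}\,\mu(dA)+\int_{|A|\ge1}\psi_A\,G(dA). \tag{3.2}$$

The first term of $K$ is the familiar forest kernel. The second records how a perturbation of the responses changes the competition between the cuts. It has no counterpart for purely random forests.

**Lemma 3.2.** *Both integrals in (3.2) converge absolutely in $L^2(\mathbb R^d)$, and $\Psi_d:=\|K\|_2^2$ is positive.*

We consider node sizes slightly above the optimal size for a single tree:

$$N=n^{2/(d+2)}w_n,\qquad \frac{\log w_n}{\log\log n}\to\infty,\qquad w_n\le n^\eta. \tag{3.3}$$

The leaves then have diameter of order $h=(N/n)^{1/d}$. Local coordinates at $x$ are given by the map $T_x:[0,1]^p\to\mathbb R^d$ with

$$(T_xz)_j=\frac{\partial_jm(x)\,(z_j-x_j)}{h_x},\qquad h_x=h\Big(\frac{\prod_{j\le d}|\partial_jm(x)|}{f(x)}\Big)^{1/d}.$$

**Theorem 3.3 (Kernel expansion of the forest).** *There is $\eta>0$, depending only on $d$ and $\kappa$, such that the following holds under (A1)–(A4) and (3.3). There are $c>0$ and functions $K_n$, depending only on $d$, $n$ and $N$, such that with probability tending to one*

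$$\sup_{x\in\mathcal X}\Big|\hat m(x)-m(x)-\frac1N\sum_{i=1}^n\varepsilon_iK_n(T_xX_i)\Big|\le N^{-1/2}w_n^{-c}.$$

*Moreover $K_n\to K$ in $L^2$, $\|K_n\|_\infty\le N^{1/10}$, and $K_n$ vanishes outside $[-h^{-1/2},h^{-1/2}]^d$.*

The expansion has no bias term, although the leaf diameter $h$ is of larger order than $N^{-1/2}$.

**Corollary 3.4 (Uniform rate and central limit theorem).** *Under the assumptions of Theorem 3.3,*

$$\sup_{x\in\mathcal X}|\hat m(x)-m(x)|=O_{\mathbb P}\Big(\sqrt{\tfrac{\log n}{N}}\Big),\qquad \sqrt N\big(\hat m(x)-m(x)\big)\xrightarrow{d}\mathcal N(0,\sigma^2\Psi_d)\quad\text{for }x\in\mathcal X.$$

*For $w_n\asymp n^\eta$ the uniform rate is $\sqrt{\log n}\;n^{-1/(d+2)-\eta/2}$.*

The asymptotic variance does not depend on $x$, $m$, $f$ or $p$. For comparison we give a version, in probability, of the lower bound of Tan et al. (2022).

**Proposition 3.5 (Single trees).** *Assume (A1)–(A3), and let $\mathcal X_0$ contain a cube $Q$. Consider any random partition of $[0,1]^p$ into boxes that each contain an observation. Assume that the partition and $X_1,\dots,X_n$ are jointly independent of $\varepsilon_1,\dots,\varepsilon_n$. Let $\tilde m=\bar Y_A$ on each cell $A$. With probability tending to one,*

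$$\int_Q\big(\tilde m(z,\tfrac12,\dots,\tfrac12)-m(z)\big)^2dz\ge c\,n^{-2/(d+2)}.$$

The partition here may even be chosen with knowledge of $m$. The forest therefore beats every honest tree by a power of $n$.

## 4 Confidence bands

The covariance of the linear term in Theorem 3.3 involves $K$ and the unknown gradient of $m$. Neither has to be estimated, because the forest reproduces its own linearization when the responses are perturbed. Perturbing responses to measure the sensitivity of an adaptive fit goes back at least to Ye (1998).

Let $\xi_1,\dots,\xi_n$ be independent standard normal variables, independent of the data. Let $\hat m^*$ be the forest with the same node size, grown on $(X_i,Y_i+\xi_i)_{i\le n}$. Let $c_n(\beta)$ be the conditional $(1-\beta)$-quantile of $\sup_{x\in\mathcal X}|\hat m^*(x)-\hat m(x)|$ given the data. It can be obtained by simulation.

**Theorem 4.1 (Asymptotic confidence band for Extra-Trees).** *Grant the assumptions of Theorem 3.3 and let $\beta\in(0,1)$. Let $\hat\sigma$ be an estimator with $\mathbb P(|\hat\sigma^2-\sigma^2|>(\log n)^{-2})\to0$, and define*

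$$\mathcal C_n(x)=\big[\hat m(x)-\hat\sigma c_n(\beta),\ \hat m(x)+\hat\sigma c_n(\beta)\big].$$

*Then $c_n(\beta)=O_{\mathbb P}(\sqrt{\log n/N})$ and*

$$\lim_{n\to\infty}\mathbb P\big(m(x)\in\mathcal C_n(x)\ \ \forall x\in\mathcal X\big)=1-\beta.$$

*Sketch of the proof.* Theorem 3.3 applies to the errors $\varepsilon_i$ and to the errors $\varepsilon_i+\xi_i$, with the same kernel. Hence

$$\hat m(x)-m(x)\approx\frac1N\sum_i\varepsilon_iK_n(T_xX_i),\qquad \hat m^*(x)-\hat m(x)\approx\frac1N\sum_i\xi_iK_n(T_xX_i).$$

Given the design, the second process is Gaussian and has the covariance of the first, up to the factor $\sigma^2$. A high-dimensional central limit theorem compares the two suprema. The details are in Section B.1.

Let us discuss the assumptions. The lower bound in (3.3) makes the signal dominate the noise at the last splits. The upper bound is an undersmoothing condition for the forest. The two are compatible only because the forest has a smaller bias than its trees. The choice $w_n=\exp(\sqrt{\log n})$ is valid whatever the value of $\eta$.

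The exponent $\eta$ comes from an ergodic theorem, and the value produced by the proof is small. We do not claim the minimax rate $n^{-2/(d+4)}$ for functions with a Lipschitz gradient. Assumption (A3) excludes the boundary of the cube in all coordinates, as well as points where an active partial derivative vanishes. Random cut points and the competition of all variables are essential to the argument. Breiman's optimized cuts, feature subsampling and fully grown trees are not covered.

**Corollary 4.2 (Finitely many trees).** *Theorem 3.3, Corollary 3.4 and Theorem 4.1 remain true if each forest is the average of $M\ge pn$ conditionally independent trees. The quantile $c_n(\beta)$ is then conditional on the data and on the trees of $\hat m$.*

**Remark 4.3 (Unknown $d$).** Grow one pilot tree with node size $\lceil n\exp(-\sqrt{\log n})\rceil$ and follow its path to a point of $\mathcal X$. With probability tending to one, the variables cut along this path are exactly the active ones; see the end of Section B.3. If $\hat d$ is their number, one may take $N=\lceil n^{2/(\hat d+2)}\exp(\sqrt{\log n})\rceil$. For $\hat\sigma^2$ one may take the residual variance of a regular histogram in these variables with mesh of order $n^{-1/(2\hat d)}$.

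---

# Supplementary material

Section A studies the reference chain and the kernel. Section B proves the results on the forest. Section C collects the concentration inequalities and the cited limit theorems.

## A The reference chain and the kernel

In this section all constants depend only on $d$. Put

$$\Gamma(A)=\min\Big\{a(A),\ \min_{j\ne k}|\ell_j-\ell_k|\Big\}.$$

### A.1 Elementary estimates

A cut is called *$s$-close* if it passes within distance $s$ of the origin, or if it creates a side whose length is within $s$ of the length of another side.

**Lemma A.1.** *For the reference chain started at any pointed box $A_0$, the following holds.*

*(i) For each $t>0$, the expected number of states with $t\le|A_i|<2t$ is $\lesssim1$. The same holds for $t\le L(A_i)<2t$, and $L(A_i)\to0$ almost surely.*

*(ii) The probability that an $s$-close cut is ever made in a state with $L\ge R$ is $\lesssim s/R$.*

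*(iii) If $a(A_0)\ge1$, then $\mathbb P(|A^{(1)}|\le s)\lesssim s$ and $\mathbb P(L(A^{(1)})\ge R)\lesssim R^{-d/(d-1)}$.*

*Proof.* With probability $1/2$ the fraction drawn for a longest side lies in $[1/4,3/4]$. The winning score is then at least $\sqrt3L/2$, so the winner has $\ell_j\ge\sqrt3L/2$ and $u\in[1/4,3/4]$. Such a step multiplies both the volume and $\sum_j\ell_j$ by at most $1-c$. This proves (i).

From $F_k(t)\le t^2/\ell_k^2$ we get $\pi_A(j,u)\le(\ell_j/L)^2$. The position of the cut thus has density at most $1/L$ on every side, and a step is $s$-close with probability $\lesssim s/L$. Summing over dyadic ranges of $L$ gives (ii).

Since $\pi_A\le1$, the retained fraction of the volume has density at most $2d$. The next state therefore has volume at most $s$ with probability $\lesssim s/|A|$. Summing over dyadic ranges of $|A|\ge1$ gives the first bound in (iii). If $L(A^{(1)})\ge R>1$, some side of $A^{(1)}$ is shorter than $s=R^{-1/(d-1)}$. This requires an $s$-close cut in a state with $L\ge R$, and (ii) applies. ∎

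**Lemma A.2 (Near ties).** *For $\epsilon>0$, the two largest of the scores $s_j(U_j)$ are within $2\epsilon$ of each other with probability $\lesssim(\epsilon/L)\log(e+L/\epsilon)$. Moreover*

$$\sum_{j}\sum_{k\ne j}\int F_j'F_k'\prod_{l\ne j,k}F_l\,dt\lesssim\frac1L\log\Big(e+\frac{L}{\Gamma(A)}\Big). \tag{A.1}$$

*Proof.* For $t<\ell_j$ we have

$$F_j'(t)\le\big(\ell_j(\ell_j-t)\big)^{-1/2}. \tag{A.2}$$

Let $\ell_k\le\ell_j$, $|z|\le\ell_j/4$ and $\Delta=\ell_j-\ell_k-z$. The density of $s_j(U_j)-s_k(U_k)$ at $z$ is at most

$$(\ell_j\ell_k)^{-1/2}\int_0^{\ell_k}\frac{\mathbb I\{v+\Delta>0\}}{\sqrt{v(v+\Delta)}}\,dv\lesssim\frac1{\ell_j}\log\Big(e+\frac{\ell_j}{|\Delta|}\Big).$$

Indeed, if $\ell_k\le\ell_j/2$, then $\Delta\ge\ell_j/4$ and the integral is at most $2\sqrt{\ell_k/\Delta}$. Otherwise we use that the integral is $\lesssim\log(e+\ell_k/|\Delta|)$.

Integration over $|z|\le2\epsilon$ shows that the two scores are within $2\epsilon$ with probability $\lesssim(\epsilon/\ell_j)\log(e+\ell_j/\epsilon)$. This bound is trivial for $\epsilon>\ell_j/8$. If $\ell_j<L$, these scores can be the two largest only if the independent score of a longest side is at most $\ell_j$. That has probability at most $(\ell_j/L)^2$, and the first claim follows. The same argument at $z=0$ gives (A.1). ∎

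### A.2 Proofs of Lemmas 3.1 and 3.2

*Proof of Lemma 3.1.* Let $V(A)=a(A)^{-1/2}$. States of volume at least $t$ have $L\ge t^{1/d}$. By Lemma A.1(ii), the smallest distance from the origin of the cuts leading to $A^{(t)}$ is below $s$ with probability $\lesssim st^{-1/d}$. Hence

$$\mathbb E_AV(A^{(t)})\le V(A)+C_1t^{-1/(2d)}. \tag{A.3}$$

For $R\ge4$ consider the Markov kernel $\mathcal P$ on pointed boxes of volume less than one that sends $A$ to $R\,A^{(R^{-d})}$. By (A.3), $\mathcal PV\le V/2+C_1$, where $C_1$ does not depend on $R$.

On $\{V\le5C_1\}$, the distances of all $2d$ faces from the origin lie between two constants $a_0$ and $a_1$. Consider $2d$ consecutive cuts that move the faces, in a fixed order, to distances in $[a_0/4,a_0/2]$. For each of these cuts the score is bounded below and all sides are bounded above. Since $F_k(t)\ge\min\{1,t^2/(2\ell_k^2)\}$, their joint density is bounded below.

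All boxes on the way have volume at least $(a_0/2)^d$. Fix $R\ge\max\{4,2/a_0\}$, so that $A^{(R^{-d})}$ is not reached during these cuts. Continuing the chain from the uniform law on $[a_0/4,a_0/2]^{2d}$ gives a common minorization of $\mathcal P$ on $\{V\le5C_1\}$.

By Proposition C.3, $\mathcal P$ has a unique invariant law $\mu$, and $\|\mathcal P^i(A,\cdot)-\mu\|_{TV}\lesssim(1+V(A))r^i$ for some $r<1$. Uniqueness implies that $\mu$ is symmetric.

Now let $a(A)\ge1$ and $i=\lfloor\log_Ra(A)\rfloor$. By (A.3), the box $R^{-i}A^{(R^{di})}$ satisfies $\mathbb EV\lesssim1$. By dilation invariance, $i$ steps of $\mathcal P$ take it to $A^{(1)}$. The distance to $\mu$ is therefore $\lesssim r^i\lesssim a(A)^{-\delta}$. For $a(A)<1$ the claim is trivial. ∎

We record some consequences. Apply Lemma 3.1, after rescaling, to $A^{(t)}$, and use Lemma A.1(i) for the later steps. This shows that the limit defining $G$ exists and is dilation invariant. It also shows that, for bounded $\Phi$ vanishing outside $\{1\le|A|<t\}$,

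$$\Big|\mathbb E_A\sum_i\Phi(A_i)-\int\Phi\,dG\Big|\lesssim\|\Phi\|_\infty\log(2t)\,\big(a(A)/t^{1/d}\big)^{-\delta}. \tag{A.4}$$

The bounds of Lemma A.1(iii) pass to $\mu$. If $\Gamma(A_0)\ge s$, a state with $\Gamma<s$ can only arise through an $s$-close cut. Letting $\Gamma(A_0)\to\infty$ in Lemma A.1(i) and (ii), and rescaling, gives

$$\mu(\Gamma<s)\lesssim s,\qquad G(t\le|A|<2t)\lesssim1,\qquad G\big(t\le|A|<2t,\ \Gamma<st^{1/d}\big)\lesssim s. \tag{A.5}$$

Since $L/\Gamma\le|A|/\Gamma^d$, it follows that, for all $t>0$,

$$\int_{t\le|A|<2t}\log^2(e+L/\Gamma)\,dG\lesssim1. \tag{A.6}$$

*Proof of Lemma 3.2.* We have $\|\mathbb I_A/|A|\|_2=|A|^{-1/2}$, which is $\mu$-integrable by Lemma A.1(iii). Further $\|\chi_{j,u}\|_2=4|A|^{-1/2}$ and $|g(A_{j,u})|\le dL(A)$. By (A.1), the $L^2$-norms of the integrands in (3.1) thus integrate to at most $C|A|^{-1/2}\log(e+L/\Gamma)$. By (A.6) this is $G$-integrable over $\{|A|\ge1\}$.

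To see that $K\ne0$, we show that $\langle K,\mathbb I_{Q_R}\rangle\to1$ as $R\to\infty$, where $Q_R=[-R,R]^d$. The contribution of the first term of (3.2) clearly tends to one. By dilation invariance, the second term contributes

$$\int_{|A|\ge R^{-d}}\langle\psi_{A,R},\mathbb I_{Q_1}\rangle\,G(dA).$$

Here $\psi_{A,R}$ is (3.1) with $g$ replaced by $g_R(B)=g(RB)/R=\mathbb E_B[\mathfrak c(A^{(R^{-d})})]$. We have $|g_R(B)|\le dL(B)$, and $g_R(B)\to0$ by Lemma A.1(i).

The functions $\chi_{j,u}$ integrate to zero, so the integrand vanishes if $L(A)<1$. Since $\|\chi_{j,u}\|_1\le4$, it is otherwise at most $C\min\{1,|A|^{-1/2}\}\log(e+L/\Gamma)$.

This bound is $G$-integrable over $\{L\ge1\}$. For large volumes, use (A.6). If $t\le|A|<2t\le1$ and $L\ge1$, then $\Gamma\le(2t)^{1/(d-1)}$. By (A.5) such boxes have measure $\lesssim t^{1/(d(d-1))}$, and the Cauchy–Schwarz inequality with (A.6) gives a summable bound over dyadic $t$. By dominated convergence the second contribution tends to zero. ∎

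## B Proofs

We write $\Lambda=\log^4n$ and $D=\lceil\log^2n\rceil$. The event $\Omega_n$ and its properties (C.1)–(C.4) are given in Lemma C.1. All statements are for large $n$.

### B.1 Proofs for Section 4

Put $\omega_i(x)=N^{-1/2}K_n(T_xX_i)$, which depends only on the active coordinates of $x$. Let $\mathcal G$ be an $n^{-7}$-net, with $n^{O(1)}$ points, of the projection of $\mathcal X$ onto the active coordinates. Define

$$Z=\max_{x\in\mathcal G}\Big|\sum_i\omega_i(x)\varepsilon_i\Big|\Big/\sigma,\qquad Z^*=\max_{x\in\mathcal G}\Big|\sum_i\omega_i(x)\xi_i\Big|.$$

**Lemma B.1.** *We have $|\omega_i(x)|\le N^{-2/5}$ and $\max_{x\in\mathcal G}|\sum_i\omega_i(x)^2-\Psi_d|\to0$ in probability. With probability tending to one,*

$$\Big|\frac{\sqrt N}{\sigma}\sup_{\mathcal X}|\hat m-m|-Z\Big|\le\frac1{\log n},\qquad\Big|\sqrt N\sup_{\mathcal X}|\hat m^*-\hat m|-Z^*\Big|\le\frac1{\log n}. \tag{B.1}$$

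*Proof.* The first bound is part of Theorem 3.3. A change of variables gives $\mathbb E\sum_i\omega_i(x)^2=\|K_n\|_2^2(1+O(h^{1/2}))$. Bernstein's inequality and a union bound give the second claim.

Theorem 3.3 holds on all of $\mathcal X_0\times[b,1-b]^{p-d}$, and it also applies to the errors $\varepsilon_i+\xi_i$. Uniformly in $x$ and up to $o_{\mathbb P}(1/\log n)$, the quantities $\sqrt N(\hat m-m)$ and $\sqrt N(\hat m^*-\hat m)$ thus equal $\sum_i\omega_i(x)\varepsilon_i$ and $\sum_i\omega_i(x)\xi_i$. In particular we may set the inactive coordinates of $x$ to $1/2$.

Let $x,x'$ differ only in active coordinates. By (C.4), a split separates them with probability at most $dn^3\|x-x'\|_\infty$, and a path has at most $n$ splits. Hence

$$|\hat m(x)-\hat m(x')|\le2dn^4\max_i|Y_i|\,\|x-x'\|_\infty,$$

and likewise for $\hat m^*$. Passing to $\mathcal G$ therefore costs $O_{\mathbb P}(n^{-2})$. ∎

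*Proof of Theorem 4.1.* Let $H_n$ be the conditional distribution function of $Z^*$ given the design. It is also the conditional distribution function given all the data. By Lemma B.1 and Proposition C.2,

$$\sup_t\big|\mathbb P(Z\le t\mid X_1,\dots,X_n)-H_n(t)\big|=o_{\mathbb P}(1),\qquad\sup_t\Big(H_n\big(t+\tfrac{C}{\log n}\big)-H_n(t)\Big)=o_{\mathbb P}(1). \tag{B.2}$$

By Markov's inequality, the conditional probability given the data that the second bound in (B.1) fails is $o_{\mathbb P}(1)$. The conditional distribution function of $\sqrt N\sup_{\mathcal X}|\hat m^*-\hat m|$ is therefore uniformly within $o_{\mathbb P}(1)$ of $H_n$. For each fixed small $\tau>0$, with probability tending to one,

$$H_n^{-1}(1-\beta-\tau)\le\sqrt N\,c_n(\beta)\le H_n^{-1}(1-\beta+\tau).$$

Both bounds depend only on the design. With probability tending to one they are $O(\sqrt{\log n})$, so multiplication by $\hat\sigma/\sigma$ changes them by less than $1/\log n$. By (B.1) and (B.2), the coverage probability lies between $1-\beta-\tau-o(1)$ and $1-\beta+\tau+o(1)$. Let $\tau\to0$. ∎

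*Proof of Corollary 4.2.* The $M$ trees make at most $Mn$ cuts. As $x$ varies, the vector of their predictions thus takes at most $(Mn+1)^p$ values. We use symmetrization and the maximal inequality for finitely many Rademacher sums. Given the data, the expected uniform distance between the finite and the infinite forest is then

$$\lesssim\max_i|Y_i|\sqrt{p\log(Mn)/M},$$

which is $\tilde O(n^{-1/2})$ on $\Omega_n$. This is negligible in Theorem 3.3 and in (B.1), so the proofs are unchanged. ∎

### B.2 Proofs for Sections 2 and 3

#### Preparations for Theorem 3.3

We fix data in $\Omega_n$ and a point $x\in\mathcal X_0\times[b,1-b]^{p-d}$. Probabilities now refer to the cut points only, and all bounds are uniform in $x$. We may assume $\kappa\le1/4$. Put

$$\rho=\frac{\sqrt{\Lambda/N}}{h},\quad H=h^{-1/(8d)},\quad\zeta=h^{1/2},\quad\lambda=\rho^{c_0},\quad\gamma=\lambda^{1/(4d+8)},\quad q=\frac{2d-1}{2d-2}.$$

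The small constant $c_0=c_0(d)$ is fixed in the proof of Lemma B.3. The number $\rho$ is the ratio of noise to signal in a leaf.

Since $\rho=\sqrt\Lambda\,w_n^{-(d+2)/(2d)}$, it tends to zero faster than any power of $1/\log n$. On the other hand, for any fixed $c>0$,

$$h^c\le\rho^2\quad\text{if }\eta\text{ is small enough.} \tag{B.3}$$

We use (B.3) for finitely many values of $c$ that depend only on $d$ and $\kappa$. This determines $\eta$.

Let $A_0\supset A_1\supset\dots\supset A_T$ be the cells of the tree that contain $x$. The following lemma and Lemma B.3 are proved in Section B.3.

**Lemma B.2 (Shape of the cells).**

*(i) We have $\mathbb E[(L(A_T)/h)^q]^{1/q}\preceq1$ and $\mathbb E[|\bar\varepsilon_{A_T}/h|^q]^{1/q}\preceq\rho$.*

*(ii) Outside an event of probability $\preceq H^{-\kappa}$, the path contains a cell with $L\le Hh$, the first such cell $A^\circ$ is reached by active cuts only, and all its active faces are at distance at least $H^{1/2}h$ from $x$.*

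For the rest of the proof of Theorem 3.3 we use the coordinates $T_x$, and we measure responses and scores in units of $h_x\asymp h$. A box $B\subset\mathbb R^d$ is identified with the cell $T_x^{-1}B$. Let $\mathcal A$ be the class of pointed boxes with $L\le CH$, where $C$ is so large that $A^\circ\in\mathcal A$. Note that $a(A^\circ)\gtrsim H^{1/2}$. The noise is represented by the signed measure

$$\nu=\frac1{Nh_x}\sum_i\varepsilon_i\,\delta_{T_xX_i}.$$

Let $B$ be a box inside a member of $\mathcal A$. Taylor's formula gives $nP(B)=N|B|(1+O(hH))$ and $(m_B-m(x))/h_x=\mathfrak c(B)+O(hH^2)$. Since $\sqrt{\Lambda/N}\le h$, (C.1)–(C.3) yield

$$\sqrt{n(B)/N}=\sqrt{|B|}\,\big(1+O(hH)\big)+O(h), \tag{B.4}$$

$$(\bar m_B-m(x))/h_x=\mathfrak c(B)+O\big(hH^2+hH\sqrt{N/n(B)}\big), \tag{B.5}$$

$$|\nu(B)|\lesssim\rho\sqrt{n(B)/N}\lesssim\rho\big(\sqrt{|B|}+h\big). \tag{B.6}$$

Call a pointed box *regular* if $\Gamma(A)\ge\gamma$ and $|A|<1/\gamma$. Then $L(A)\le\gamma^{-d}\le H$ and $|A|\ge\gamma^d$. Call $(j,u)$ *admissible* if $t=s_j(u)$ satisfies $t\ge\lambda$ and $|t-\ell_k|\ge\lambda$ for all $k\ne j$. Let $\psi_A^\lambda$ be (3.1) restricted to admissible pairs, and define

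$$K_n=\int_{A\text{ regular}}\frac{\mathbb I_A}{|A|}\,\mu(dA)+\int_{A\text{ regular},\,|A|\ge1}\psi_A^\lambda\,G(dA). \tag{B.7}$$

By the proof of Lemma 3.2 and dominated convergence, $K_n\to K$ in $L^2$. The support of $K_n$ lies in $[-H,H]^d$. Moreover $\|K_n\|_\infty\lesssim\lambda^{-C}\log n\le N^{1/10}$ for small $\eta$.

For $A\in\mathcal A$ with $|A|\ge1$, let $\hat\pi_A(j,u)$ be the density with which steps 2 and 3 of the algorithm, applied to $A$, cut the active coordinate $j$ at the fraction $u$. Put

$$R(A)=\sum_{j\le d}\int_0^1(\hat\pi_A-\pi_A)(j,u)\,g(A_{j,u})\,du,$$

and $R(A)=0$ for all other boxes.

**Lemma B.3 (Linearization of one split).** *Let $A\in\mathcal A$ with $|A|\ge1$.*

*(i) We have $\hat\pi_A\le2$ and $\sum_j\int|\hat\pi_A-\pi_A|\,du\preceq\rho|A|^{-1/2}/L(A)$. In particular $R(A)=\tilde O(\rho|A|^{-1/2})$. An inactive coordinate is cut with probability $\lesssim\rho^2/L(A)^2$.*

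*(ii) If $A$ is regular, then $R(A)=\nu(\psi_A^\lambda)+O(\rho\lambda^{1/4})$.*

#### Proof of Theorem 3.3

Write

$$\frac{\hat m(x)-m(x)}{h_x}=\mathbb E[E_1]+\mathbb E[E_2],\qquad E_1=\frac{\bar m_{A_T}-m(x)}{h_x},\quad E_2=\frac{\bar\varepsilon_{A_T}}{h_x}.$$

By Lemma B.2(i), the $L^q$-norms of $E_1$ and $E_2$ are $\tilde O(1)$ and $\tilde O(\rho)$, respectively.

*Step 1: the stopping rule.* Call $A\in\mathcal A$ *ambiguous* if $|A|\le\zeta$ or $\big||A|-1\big|\le\zeta$. By (B.4), a box that is not ambiguous is split by the tree exactly when $|A|\ge1$.

If $|A|\ge1$, the pairs $(j,u)$ that lead to an ambiguous box have Lebesgue measure $\lesssim\zeta$. From any box in $\mathcal A$, the reference chain reaches volume less than one in $O(\log n)$ steps on average. It therefore moves to an ambiguous box on the way with probability $\tilde O(\zeta)$.

*Step 2: the term $E_1$.* Let $\hat g(A)$ be the expectation of $E_1$ when the tree is grown from the cell $A$, with $\hat g(A)=0$ for empty cells. Always $|\hat g(A)|\lesssim L(A)$, also after inactive cuts. Put $e=\hat g-g$, so that $|e|\lesssim H$ on $\mathcal A$.

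If $A$ is not ambiguous and $|A|<1$, then $|e(A)|\lesssim\zeta$ by (B.5). If $A$ is not ambiguous and $|A|\ge1$, we condition on the next split and use Lemma B.3(i) for the inactive cuts. This gives

$$e(A)=\sum_j\int\pi_A(j,u)\,e(A_{j,u})\,du+\sum_j\int(\hat\pi_A-\pi_A)(j,u)\,\hat g(A_{j,u})\,du+O(\rho^2). \tag{B.8}$$

The middle term is $\tilde O(\rho)$. Iterate (B.8) along the reference chain until it reaches an ambiguous box or a volume below one. By Step 1,

$$e(A)=\tilde O(\rho+\zeta H)=\tilde O(\rho)$$

for all $A\in\mathcal A$ that are not ambiguous.

With this bound, replacing $\hat g$ by $g$ in the middle term of (B.8) costs only $\tilde O(\rho^2+\zeta H)=\tilde O(\rho^2)$. A second iteration gives

$$\hat g(A^\circ)=g(A^\circ)+\mathbb E_{A^\circ}\sum_iR(A_i)+\tilde O(\rho^2), \tag{B.9}$$

where the sum runs along the reference chain. Terms after a visit to an ambiguous box contribute only $\tilde O(\zeta\rho)$.

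The term $g(A^\circ)$ is the first-order bias, and it cancels. Indeed $\int\mathfrak c\,d\mu=0$ by symmetry. Since $q<d/(d-1)$, Lemma A.1(iii) bounds the $q$-th moment of $\mathfrak c$ under $\mu$ and under the law of $A^{(1)}$. Hölder's inequality, Lemma 3.1 and (B.3) give

$$|g(A^\circ)|\lesssim a(A^\circ)^{-\delta(1-1/q)}\lesssim\rho^2.$$

In the sum in (B.9), the boxes with $|A_i|\ge1/\gamma$ contribute $\tilde O(\rho\sqrt\gamma)$, by Lemmas B.3(i) and A.1(i). By (A.4) and (B.3), the remaining boxes contribute

$$\int_{1\le|A|<1/\gamma}R\,dG+\tilde O(\rho^2).$$

By (A.5), this range has $G$-measure $O(\log n)$, and its irregular boxes have $G$-measure $O(\gamma)$. We apply Lemma B.3(ii) to the regular ones.

Finally, the exceptional event of Lemma B.2(ii) contributes $\tilde O(H^{-\kappa(1-1/q)})=\tilde O(\rho^2)$, by Hölder's inequality. Its complement is determined by the path up to $A^\circ$. Altogether,

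$$\mathbb E[E_1]=\int_{A\text{ regular},\,|A|\ge1}\nu(\psi_A^\lambda)\,G(dA)+\tilde O(\rho\sqrt\gamma). \tag{B.10}$$

*Step 3: the term $E_2$.* From $A^\circ$ on, couple the path of the tree with the reference chain, maximally at each step. By Lemma B.3(i) and Step 1, they end in the same leaf except with probability $\tilde O(\rho)$. By Lemma B.2(ii), Lemma 3.1 and (B.3), the law of $A_T$ is then within $\tilde O(\rho)$ of $\mu$ in total variation.

Let $\mathcal E$ be the event that $A_T$ has only active cuts and is a regular box of volume less than one. By (A.5), $\mathbb P(\mathcal E^c)\preceq\gamma$. Hölder's inequality gives $\mathbb E[|E_2|;\mathcal E^c]\preceq\rho\gamma^{1-1/q}$.

On $\mathcal E$, (B.4) and (B.6) give $E_2=(1+O(\zeta))\,\nu(A_T)/|A_T|$ and $|\nu(A_T)|/|A_T|\lesssim\rho\gamma^{-d/2}$. Hence

$$\mathbb E[E_2]=\int_{A\text{ regular}}\frac{\nu(A)}{|A|}\,\mu(dA)+\tilde O\big(\rho^2\gamma^{-d/2}+\rho\gamma^{1-1/q}\big). \tag{B.11}$$

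*Step 4: conclusion.* Adding (B.10) and (B.11) gives

$$\frac{\hat m(x)-m(x)}{h_x}=\nu(K_n)+\tilde O\big(\rho\gamma^{1/(2d-1)}\big).$$

Multiply by $h_x$ and recall that $h\rho=\sqrt{\Lambda/N}$. Since $\gamma$ is a fixed power of $\rho$, and $w_n$ exceeds every power of $\log n$, the remainder is at most $N^{-1/2}w_n^{-c}$. ∎

#### Remaining proofs

*Proof of Corollary 3.4.* By Lemma B.1 and the sub-Gaussian maximal inequality, applied given the design, $Z=O_{\mathbb P}(\sqrt{\log n})$. The rate follows from (B.1). At a single point, $\sum_i\omega_i(x)^2\to\Psi_d$ in probability and $\max_i|\omega_i(x)|\to0$. Lindeberg's theorem, applied given the design, and Theorem 3.3 yield the central limit theorem. ∎

*Proof of Proposition 3.5.* Condition on the design and the partition. Let $v_A$ be the $d$-dimensional volume of the intersection of the cell $A$ with $Q\times\{1/2\}^{p-d}$, and put $v=n^{-d/(d+2)}$. On $Q$, the function $m$ is monotone in each coordinate with slope bounded away from zero. So any constant has squared error at least $cv_A^{1+2/d}$ on this intersection. If the cells with $v_A\ge v$ cover half of $Q$, the claim follows.

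Otherwise note that the cells with $n(A)>4nv_A/|Q|$ cover at most a quarter of $Q$. Hence at least $|Q|/(4v)$ cells satisfy $0<v_A<v$ and $n(A)\le4nv_A/|Q|$. Each of them contributes at least $v_A(\bar\varepsilon_A+b_A)^2$, for some constant $b_A$. By the Paley–Zygmund inequality, this exceeds $cv_A/n(A)\ge c'/n$ with probability at least $c$, independently across cells. With probability tending to one, the total is $\gtrsim1/(nv)=n^{-2/(d+2)}$. ∎

*Proof of Proposition 2.1.* For a box $A$ and a coordinate $j$, let $f_j(t)$ be the average of $f$ over the slice $\{z\in A:z_j=t\}$. Let $m_j(t)$ be the $f$-weighted average of $m$ over this slice. If $|m_j'|\ge c$ on the $j$-th side, then $S_j(A,u)\gtrsim\ell_j\sqrt{u(1-u)}$. Applied to a longest side, this gives the bound in (A4) with $\kappa=2$. In case (a), $m_j'$ is an average of $\partial_jm$, and the claim follows.

In case (b), $m_j'$ is the slice average of $\partial_jm$ plus the slice covariance of $m$ and $\partial_jf/f$. Hence $m_j'=\partial_jm(x)+O(L(A))$ for $x\in A\cap\mathcal X_0$. This settles the boxes with $L(A)\le r_0$, for some $r_0>0$.

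The function $m_j$ is $C^{2d+1}$ jointly in $t$ and the $2d-2$ endpoints of the other sides, which we allow to degenerate. Fix the coefficients $\theta_{kr}$ with $k\ne j$. If the first $2d$ derivatives of $m_j$ vanish at some $t$, a triangular linear system expresses $(\theta_{jr})_r\in\mathbb R^{2d}$ as a $C^1$ function of these $2d-1$ parameters. Such coefficients form a null set. By Fubini's theorem and compactness, almost every $\theta$ satisfies

$$\max_{1\le r\le2d}|m_j^{(r)}(t)|\ge c\qquad\text{for all }j,\ t\text{ and }A.$$

Now let $L(A)>r_0$, and let $j$ be a longest side, with left endpoint $t_0$. Put

$$\Phi(t)=\int_{t_0}^t(m_j(s)-m_A)f_j(s)\,ds.$$

For the cut at $t$ we have $|\Phi(t)|\lesssim S_j$. Since $m_j=m_A+\Phi'/f_j$, also $\max_{1\le r\le2d+1}|\Phi^{(r)}(t)|\ge c$ for all $t$, and $\Phi$ is uniformly bounded in $C^{2d+2}$. The side thus splits into a bounded number of intervals, on each of which one of these derivatives stays away from zero.

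On an interval where $|\Phi^{(r)}|\ge1$, the set $\{|\Phi|\le s\}$ has measure at most $C_rs^{1/r}$ (Carbery et al., 1999). This gives (A4) with $\kappa=1/(2d+1)$. Finally, Fubini's theorem in $\theta_{j1}$ shows that $\{\partial_jm=0\}$ is a null set for almost every $\theta$. ∎

### B.3 Proofs of the auxiliary results

*Proof of Lemma B.2.* This proof uses the original coordinates.

*One split.* Let $A=A_i$ with $i<\min\{T,D\}$. By (C.1), $nP(A)\ge N/2$, so $L=L(A)\gtrsim h$ and

$$\rho_A:=\sqrt{\Lambda/n(A)}\,/L\le\rho h/L\lesssim\rho.$$

An empty sub-box has probability at most $\Lambda/n$. The observations thus span all but a fraction $O(\Lambda/N)$ of each side. In particular, each cut fraction has density at most $2$.

By (C.1), the weights $\sqrt{n(A^-)n(A^+)}/n(A)$ and $\sqrt{P(A^-)P(A^+)}/P(A)$ differ by $O(\sqrt{\Lambda/n(A)})$. Together with (C.2) and (C.3) this gives

$$|\hat S_j(A,u)-S_j(A,u)|\lesssim\rho_AL\qquad\text{for all }j\le p.$$

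Here $S_j=0$ for inactive $j$. For active $j$ we have $S_j\lesssim\ell_j\sqrt{u(1-u)}$, because the slice averages $m_j$ from the proof of Proposition 2.1 are uniformly Lipschitz.

If an active coordinate $j$ wins, all active population scores are $\lesssim\ell_j+\rho_AL$. If an inactive coordinate wins, they are all $\lesssim\rho_AL$. Therefore (A4) implies the following.

- **(a)** An active coordinate $j$ is cut at $u$ with density $\lesssim(\ell_j/L+\rho_A)^\kappa$.
- **(b)** A given inactive coordinate is cut at $u$ with density $\lesssim\rho_A^\kappa$. The total probability of an inactive cut is also $\lesssim\rho_A^\kappa$.
- **(c)** With probability at least $1/2$, the winner has population score at least $cL$. It is then active, and $\Sigma:=\sum_{j\le d}\ell_j$ is multiplied by at most $1-c$.

By (c) and Markov's inequality, $\mathbb P(T>D)\lesssim(1-c)^D/h\le n^{-10}$. As $|\bar\varepsilon_{A_T}|\le\sqrt\Lambda$, we may ignore this event.

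*A Lyapunov function.* Let $\theta=1-1/(2d)$. Let $\varphi(A)$ be the sum, over the $2d$ active faces, of their distance from $x$ raised to the power $-\theta$. Let $a(A)$ be the smallest of these distances. Put $W=\Sigma^\theta\varphi$, and let $J$ be the product of the inactive side lengths raised to the power $-\theta$. Primes denote values after the split.

By (a), for any fixed $\tau>0$ and large $n$,

$$\mathbb E[\varphi'-\varphi]\lesssim\sum_{j\le d}(\ell_j/L+\rho_A)^\kappa\ell_j^{-\theta}\le\tau\varphi+C_\tau L^{-\theta}. \tag{B.12}$$

For the last inequality, treat the sides with small $\ell_j/L$ separately and use $\ell_j^{-\theta}\le\varphi$ for them. Since $W'\le\Sigma'^\theta\varphi+\Sigma^\theta(\varphi'-\varphi)$, property (c) and a small $\tau$ give

$$\mathbb EW'\le(1-c)W+C.$$

The first cut on an inactive coordinate retains a fraction of at least $b$. At most $D$ inactive coordinates have been cut before. So (b) gives $\mathbb EJ'\le(1+CD\rho^\kappa)J$.

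A split changes only one of $W$ and $J$, so $W'J'=W'J+W(J'-J)$. Using $D^2\rho^\kappa\to0$ and $W(A_0)\lesssim1$, induction yields $\mathbb E[J(A_i);\,i\le T]\le2$ and

$$\mathbb E\big[W(A_i)J(A_i);\ i\le T\big]\lesssim1\qquad\text{for all }i\le D. \tag{B.13}$$

*Proof of (i).* The leaf has $nP(A_T)\le2N$, so $La^{d-1}J^{-1/\theta}\lesssim h^d$. Since $d\ge2$ and $J\ge1$, it follows that

$$(L/h)^d\lesssim\big(J^{1/\theta}L/a\big)^{d-1}.$$

As $q=\theta d/(d-1)$, this gives $(L/h)^q\lesssim WJ$. Summing (B.13) over $i\le D$ proves the first bound.

If a split retains the fraction $\phi$ of a side, the new cell $A'$ has $nP(A')\gtrsim\phi N$. It is not empty, so (C.1) gives $n(A')\gtrsim\phi N/\Lambda$. For an inactive coordinate not cut before, $\phi\ge b$. For each of the at most $d+D$ other coordinates, the candidate cut has $\mathbb E\phi^{-q/2}\lesssim1$, because $q<2$. Summing over these coordinates and over $D$ steps gives $\mathbb E[(N/n(A_T))^{q/2};\,T\le D]\preceq1$. Now (C.3) proves the second bound.

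*Proof of (ii).* A cell with $L>Hh$ has $\rho_A\le\rho/H$. By (b), an inactive cut is made in such a cell with probability $\lesssim DH^{-\kappa}$.

By (B.12) and (B.13), $\mathbb E[\Sigma(A_i)^\theta\varphi(A_{i+1});\,i<T]\lesssim1$. So a cell with $L>Hh$ is followed by one with $a<H^{1/2}h$ with probability $\lesssim DH^{-\theta/2}\le DH^{-\kappa}$.

Outside these events, every cell up to the first one with $L\le Hh$ has only active cuts and satisfies $a\ge H^{1/2}h$. Such a cell has $nP\gtrsim NH^{d/2}$ and is not a leaf. ∎

*Proof of Lemma B.3.* We return to the local coordinates. As in the previous proof, the cut fractions have densities at most $2$, whence $\hat\pi_A\le2$. The active fractions are within $O(h^2)$ of independent uniform variables in total variation. This error is negligible in (i) and (ii), so we take them to be uniform. A cut with an empty part is given the score zero.

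*The scores.* By (B.4), $\sqrt{n(A^-)/n(A)}=\sqrt u+O(hH)$, and similarly for $A^+$. Also $\mathfrak c(A^+)-\mathfrak c(A^-)=\ell_j/2$. By (B.5), the part of the signed score that comes from $m$ equals $s_j(u)+O(hH^2)$. For an inactive coordinate this part is $O(hH)$, by (C.2).

By (C.3), the part that comes from the errors is $O(\rho|A|^{-1/2})$. If $j$ is active and $u(1-u)\ge h$, it equals $\nu(\chi_{j,u})+O(\zeta)$, by (B.4) and (B.6).

Put $\epsilon=C\rho|A|^{-1/2}$ with $C$ large. It dominates $hH^2$ by (B.3). Then all inactive scores are at most $\epsilon$, and for active $j$,

$$|\hat S_j(A,u)-s_j(u)|\le\epsilon,\qquad \hat S_j(A,u)=s_j(u)+\nu(\chi_{j,u})+O(\zeta)\ \text{ if }s_j(u)\ge\lambda/2. \tag{B.14}$$

*Proof of (i).* Use the same fractions for the tree and for the reference chain. They select the same cut unless the two largest reference scores are within $2\epsilon$, and Lemma A.2 bounds the probability of this. An inactive cut requires that a longest side has reference score at most $2\epsilon$. This has probability $\lesssim\epsilon^2/L^2$.

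*Proof of (ii).* Now all sides lie in $[\gamma,\gamma^{-d}]$, and $\rho\ll\lambda\ll\gamma$. We may enlarge $\epsilon$ to $C\rho$. Write $t=s_j(u)$.

We begin with the pairs that are not admissible. By (B.14),

$$|\hat\pi_A-\pi_A|(j,u)\le\mathbb I\{t\le2\epsilon\}+\sum_{k\ne j}\big(F_k(t+2\epsilon)-F_k(t-2\epsilon)\big).$$

The inadmissible values of $t$ form at most $d$ intervals of length at most $2\lambda$. Since $\Gamma(A)\ge\gamma$, they stay at distance at least $\gamma/2$ from $\ell_j$. By (A.2), $F_j'\lesssim1/\gamma$ on these intervals, and their $2\epsilon$-neighborhood has $F_k$-measure $\lesssim\sqrt{\lambda/\gamma}$. Integration against $F_j'(t)\,dt$ gives

$$\sum_j\int_{(j,u)\text{ not admissible}}|\hat\pi_A-\pi_A|\,du\lesssim\gamma^{-2}\rho\sqrt\lambda. \tag{B.15}$$

Next let $(j,u)$ be admissible, and put $t'=\hat S_j(A,u)$. This score beats all inactive ones. We claim that, for active $k\ne j$,

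$$\mathbb P\big(\hat S_k(A,U_k)<t'\big)=F_k(t)+F_k'(t)\,\nu(\chi_{j,u}-\bar\chi_{k,t})+O(\lambda^{-C}\rho^{3/2}), \tag{B.16}$$

and that the same holds with $\le$ in place of $<$. Here the exponent $C$ depends only on $d$. If $t\ge\ell_k+\lambda$, both sides equal one.

Otherwise $\lambda\le t\le\ell_k-\lambda$, and $s_k(v)=t$ has two solutions $v^\pm$. The comparison of $\hat S_k(A,v)$ with $t'$ is decided by the sign of $s_k(v)-t$, unless $|s_k(v)-t|\le4\epsilon$. By (A.2), this exception consists of two intervals around $v^\pm$ of length $\lesssim\rho/\lambda$. On them $v(1-v)\ge\lambda^C$. We have the identity

$$\nu(\chi_{k,v})=\frac4{|A|}\Big(\sqrt{\frac v{1-v}}\,\nu(A)-\frac{\nu(A^-)}{\sqrt{v(1-v)}}\Big).$$

Apply (B.6) to $A$, to $A^-$ and to the slab between the cuts at $v$ and $v^\pm$. On the two intervals this gives $\nu(\chi_{k,v})=\nu(\chi_{k,v^\pm})+O(\lambda^{-C}\rho^{3/2})$.

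Each half of $(0,1)$ accounts for half of $F_k$. By (B.14), the probability in (B.16) therefore equals

$$\frac12\sum_\pm F_k\Big(t+\nu(\chi_{j,u})-\nu(\chi_{k,v^\pm})+O(\lambda^{-C}\rho^{3/2})\Big).$$

Near $t$, both $F_k'$ and $F_k''$ are $O(\lambda^{-C})$. Taylor's formula proves (B.16).

Whatever the rule for ties, $\hat\pi_A(j,u)$ lies between the products over $k\ne j$ of the two versions of (B.16). Hence

$$(\hat\pi_A-\pi_A)(j,u)=\sum_{k\ne j}F_k'(t)\prod_{l\ne j,k}F_l(t)\;\nu(\chi_{j,u}-\bar\chi_{k,t})+O(\lambda^{-C}\rho^{3/2}).$$

Fix $c_0$ so small that $\lambda^{-C}\rho^{1/2}\le\sqrt\lambda$. Multiply by $g(A_{j,u})$, which is $O(\gamma^{-d})$, integrate, and add (B.15). The total error is $\lesssim\gamma^{-d-2}\rho\sqrt\lambda=\rho\lambda^{1/4}$. ∎

*Proof of the claim on the pilot tree in Remark 4.3.* The pilot path is an initial segment of the path in Lemma B.2. The cell $A^\circ$ contains $\lesssim NH^d$ observations, which is fewer than the pilot node size. With probability tending to one, the pilot path therefore has only active cuts.

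Its last cell has volume $\lesssim\exp(-\sqrt{\log n})$. By (B.13), it satisfies $L/a\preceq1$ with probability tending to one. Since $L^d\le|A|(L/a)^{d-1}$, we get $L\to0$, so every active coordinate has been cut. ∎

## C Concentration inequalities and limit theorems

Let $\mathcal R$ be the class of boxes in $[0,1]^p$ that restrict at most $D$ inactive coordinates.

**Lemma C.1.** *There are events $\Omega_n$ with $\mathbb P(\Omega_n)\to1$ on which, for all $B\in\mathcal R$,*

$$\big|\sqrt{n(B)}-\sqrt{nP(B)}\big|\le\sqrt\Lambda, \tag{C.1}$$

$$|\bar m_B-m_B|\le L(B)\sqrt{\Lambda/n(B)}\qquad\text{if }n(B)\ge1, \tag{C.2}$$

$$|\bar\varepsilon_B|\le\sqrt{\Lambda/n(B)}\qquad\text{if }n(B)\ge1, \tag{C.3}$$

*and on which*

$$\text{any two observations differ by at least }n^{-3}\text{ in each active coordinate.} \tag{C.4}$$

*Proof.* Let $t=\log^3n$. There are $\exp(O(t))$ boxes in $\mathcal R$ with corners in $n^{-2}\mathbb Z^p$. On a box $B$ we have $|m-m_B|\lesssim L(B)$. By Bernstein's inequality and a union bound, with probability tending to one all these boxes satisfy

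$$|n(B)-nP(B)|\lesssim\sqrt{t\,nP(B)}+t,\qquad\Big|\sum_{X_i\in B}(m(X_i)-m_B)\Big|\lesssim L(B)\big(\sqrt{t\,nP(B)}+t\big).$$

Likewise, each of the $pn^2$ grid slabs of width $n^{-2}$ contains $O(\log n)$ observations.

A general $B\in\mathcal R$ differs from the largest grid box inside it by a subset of $O(D)$ slabs. This difference has $O(t)$ observations and probability $O(D/n^2)$, so both bounds extend to $\mathcal R$. The first implies (C.1). The second, together with the trivial bound $|\bar m_B-m_B|\lesssim L(B)$, implies (C.2).

Given the design, $\mathcal R$ picks out $\exp(O(t))$ subsets of the sample. The sub-Gaussian tail bound and a union bound give (C.3). Finally, (C.4) fails with probability $O(1/n)$. ∎

The next statement is the special case that we need of Proposition 2.1 and Lemma A.1 (Nazarov's inequality) in Chernozhukov et al. (2017).

**Proposition C.2.** *Let $\omega_{ij}$, $i\le n$, $j\le J$, be real numbers with $|\omega_{ij}|\le\alpha$ and $c\le\sum_i\omega_{ij}^2\le C$ for all $j$. Let $\varepsilon_i$ be i.i.d. as in (A1), and let $\xi_i$ be i.i.d. standard normal. Put $Z=\max_j|\sum_i\omega_{ij}\varepsilon_i|/\sigma$ and $Z^*=\max_j|\sum_i\omega_{ij}\xi_i|$. Then, for all $t$ and $r>0$,*

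$$|\mathbb P(Z\le t)-\mathbb P(Z^*\le t)|\lesssim\big(\alpha^2\log^7(Jn)\big)^{1/6},\qquad\mathbb P(t<Z^*\le t+r)\lesssim r\sqrt{\log(2J)}.$$

We use Harris' theorem in the form given by Hairer and Mattingly (2011).

**Proposition C.3.** *Let $\mathcal P$ be a Markov kernel and $V\ge0$ a function with $\mathcal PV\le\vartheta V+C_1$, where $\vartheta<1$. Suppose that, for some $v>2C_1/(1-\vartheta)$, all measures $\mathcal P(z,\cdot)$ with $V(z)\le v$ dominate a common non-zero measure. Then $\mathcal P$ has a unique invariant probability measure $\mu$, and there are $C$ and $r<1$ such that*

$$\|\mathcal P^i(z,\cdot)-\mu\|_{TV}\le C(1+V(z))\,r^i\qquad\text{for all }z\text{ and }i.$$
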